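\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\hth}{\hat\theta}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Norm}[1]{\left\|#1\right\|}

\begin{document}

\title{The Stochastic Heat Equation with Time-independent White Noise\\ in the Critical Dimension:\\ Phase Transition and Exact Asymptotics for the Skorohod Solution}
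\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the Skorohod stochastic heat equation on $\R^4$, driven by a time-independent white noise mollified at scale $\e$. We prove that it has a sharp phase transition at the noise intensity $4\pi^2/\log(1/\e)$. Below this value the solution has an explicit log-normal limit and Gaussian spatial fluctuations, although all its moments of order $p>1$ blow up. Above it the solution and its spatial averages vanish in the limit. For fixed mollification and small intensity $\theta$, we show that the solution decays exponentially in time at the rate $\exp(-(8\pi^2+o(1))/\theta)$. The main tool is a trace inequality, with optimal constant, for the Brownian path in $\R^4$.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the following {\it stochastic heat equation} (SHE):
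\begin{equation}\label{E:SHE}
\begin{cases}
(\partial_t-\Delta)\,u(t,x)=\sqrt\theta\; u(t,x)\,\dot W_\e(x), & x\in\R^4,\ t>0,\\
u(0,\cdot)=1,
\end{cases}
\end{equation}
where $\theta,\e>0$. Here $W=\{W(h):h\in L^2(\R^4)\}$ is a time-independent white noise, $\dot W_\e=\varrho_\e*\dot W$, and the product is taken in the {\it Skorohod} (Wick) sense. We write $u_{\e,\theta}$, or simply $u$, for the mild solution.

\begin{assumption}[Noise]\label{A:Noise}
The function $\varrho$ is smooth, even, nonnegative, supported in the unit ball, and has integral one. We set $\varrho_\e=\e^{-4}\varrho(\cdot/\e)$, $\gamma_\e=\varrho_\e*\varrho_\e$ and $\ell=\log(1/\e)$.
\end{assumption}

\begin{remark}[Critical dimension]
In dimension $d$, the diffusive rescaling that turns $\e$ into $1$ turns $\theta$ into $\theta\e^{4-d}$. Thus $d=4$ is the scale-invariant case:
\begin{equation}\label{E:scale}
u_{\e,\theta}(t,x)\overset{\rm law}{=}u_{1,\theta}(t/\e^2,x/\e).
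\end{equation}
\end{remark}

Chen and Eisenberg \cite{CE}, following Hu \cite{Hu} and Balan {\it et al} \cite{BCC}, studied the solvability in $L^2(\Omega)$ and the moment asymptotics of a family of Skorohod equations with time-independent noise. For the SHE with white noise, the $L^2(\Omega)$-solution is global if $d=1$, local if $d=2$, and absent if $d\ge3$; see \cite[Example 2.1]{CE}. Quastel {\it et al} \cite{QRV} showed that for $d=2$ the solution continues in $L^1(\Omega)$ for all times. So the blow-up of moments does not mark the end of solvability, and one is led to ask what happens in the critical dimension.

For {\it space-time} white noise the critical dimension is two. There Caravenna {\it et al} \cite{CSZ} found a phase transition at intensities of order $1/\ell$, and Berger and Lacoin \cite{BL} found the asymptotics of the free energy of the corresponding polymer. Both works rely on independence in time and on a second moment that is bounded below the threshold. Neither is available for \eqref{E:SHE}; see Example \ref{Eg:mom}. For time-independent noise in $d=4$, the results we know of concern the elliptic equation on the torus with the renormalized ordinary product. Gabriel and Rosati \cite{GR} found the limit of each term of its expansion, and the sum of these limits converges for $\theta\ell<2\pi^2$. Deng and Shen \cite{DS} proved Gaussian fluctuations when $\theta\ell$ is sufficiently small. They single out the $n!$ pairings of two $n$-th order terms as a main difficulty, and the same pairings are present in \eqref{E:SHE}.

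\bigskip
We now state the main results. The first one locates the transition for \eqref{E:SHE} exactly and describes both phases.

\begin{theorem}[Phase transition]\label{T:main}
Under Assumption \ref{A:Noise}, fix $\hth>0$, set
\begin{equation}\label{E:theta}
\theta=\frac{4\pi^2\,\hth}{\log(1/\e)},
\end{equation}
and let $\e\to0$. Let $t>0$, $x\in\R^4$ and $f\in C_c(\R^4)$.

\noindent(1) If $\hth<1$, then the following limits hold in law.
\begin{enumerate}
\item[(1-i)] With $N$ a standard normal variable,
\[
u(t,x)\Longrightarrow\exp\left(\sigma N-\frac{\sigma^2}2\right),\qquad \sigma^2=\frac12\log\frac1{1-\hth}.
\]
\item[(1-ii)] Jointly for finitely many pairs $(t,f)$,
\[
\theta^{-1/2}\langle u(t,\cdot)-1,f\rangle\Longrightarrow(1-\hth)^{-1/2}\langle v(t,\cdot),f\rangle,
\]
where $(\partial_t-\Delta)v=\dot W$ and $v(0,\cdot)=0$.
\end{enumerate}
\noindent(2) If $\hth\ge1$, then $u(t,x)\to0$ in probability. If $\hth>1$, then also $\langle u(t,\cdot),f\rangle\to0$ in probability.
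\end{theorem}

The second result concerns large times, with the noise fixed.

\begin{theorem}[Exact asymptotics]\label{T:asym}
Under Assumption \ref{A:Noise}, for each $\delta\in(0,1)$ there is $\theta_0>0$ with the following property. For every $\theta\in(0,\theta_0)$ there is $c>0$ such that, for all large $t$, with probability at least $1-e^{-ct}$,
\begin{equation}\label{E:asym}
-\exp\left(-\frac{8\pi^2-\delta}{\theta}\right)\le\frac1t\log u_{1,\theta}(t,0)\le-\exp\left(-\frac{8\pi^2+\delta}{\theta}\right).
\end{equation}
\end{theorem}

Both theorems rest on the asymptotics of a random variational constant. For a bounded, compactly supported $V\ge0$, define
\[
\M(V):=\sup\left\{\int_{\R^4}Vf^2\ud x:\ f\in H^1(\R^4),\ \Norm{\nabla f}_2\le1\right\}.
\]

\begin{theorem}[Trace inequality]\label{T:trace}
Let $B$ be a Brownian motion in $\R^4$ with generator $\Delta$, and let $\mu_\e=\int_0^1\gamma_\e(\cdot-B_s)\ud s$. Then $\M(\mu_\e)/\ell\to1/(4\pi^2)$ in probability. Moreover, for each $\eta>0$ there is $c>0$ such that, for small $\e$,
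\begin{equation}\label{E:trace}
\bP\left(\M(\mu_\e)>(1+\eta)\frac{\ell}{4\pi^2}\right)\le\e^{c}.
\end{equation}
\end{theorem}

Two kinds of test functions compete in Theorem \ref{T:trace}. Those spread along the whole path give the stated constant. Those concentrated where the path is exceptionally thick also give a value of order $\ell$, which is controlled by the best constant $S$ in Sobolev's inequality. The first kind wins because $8\pi^2<S^2=32\pi^2/3$.

Several ideas are taken from earlier work. Freezing one of the two paths in the second moment is due to Birkner \cite{Bir}. The solution is viewed as the density of a randomly shifted noise in \cite{QRV}, and a related detection problem is studied in \cite{BP}. The law of large numbers for the Green function along a four-dimensional path goes back to Lawler \cite{Law}. Proposition \ref{P:overlap} is a version for several paths of a theorem of Le Gall \cite{LG}, and has a planar analogue in \cite{LZ}. The use of a chaos of growing order, the coarse graining, and the convexity argument in Section \ref{S:lower} are modeled on \cite{BL}. To the best of our knowledge, the three theorems above are new. We do not determine the behavior of the spatial averages at $\hth=1$.

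\bigskip
Section \ref{S:Ex} contains two examples and Section \ref{S:Pre} the preliminaries. Theorem \ref{T:trace} is proved in Section \ref{S:trace} and Theorem \ref{T:main} in Section \ref{S:main}. The two bounds in \eqref{E:asym} occupy Sections \ref{S:upper} and \ref{S:lower}. Two lemmas are proved in the appendix.

\section{Examples on solvability and asymptotics}\label{S:Ex}

In both examples $\theta$ is given by \eqref{E:theta}.

\begin{example}[Moments]\label{Eg:mom}
The transition is invisible to moments. By \eqref{E:FK} below and H\"older's inequality, for $p>1$ and $h\in L^2(\R^4)$,
\[
\Norm{u(t,0)}_p\ge\exp\left(-\frac{\Norm h_2^2}{2(p-1)}\right)\bE_0\exp\left(\sqrt\theta\int_0^t(\varrho_\e*h)(B_s)\ud s\right).
\]
Take $h=A\theta^{-1/2}\e^{-2}1_{\{|x|\le2\e\}}$, so that $\Norm h_2^2=O(\ell)$. The path stays in $\{|x|\le\e\}$ with probability at least $ce^{-Ct/\e^2}$. Choosing $A$ large, we find $\log\Norm{u(t,0)}_p\ge t/\e^2$ for every $\hth>0$ and all small $\e$.
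\end{example}

\begin{example}[Fractional SPDEs]
Replace $\partial_t$ in \eqref{E:SHE} by the Caputo derivative of order $b\in(1/2,1)$. This is the equation of \cite{CE} with $a=\nu=2$ and $r=0$. Comparing the Laplace transforms of the chaos kernels shows that its solution is $\int_0^\infty u(\tau,x)\pi_t(\mathrm d\tau)$, where $\pi_t$ is the law of the inverse $b$-stable subordinator at time $t$. Parts (1-i) and (2) of Theorem \ref{T:main} hold for it unchanged.

Indeed, if $\hth<1$, Propositions \ref{P:overlap} and \ref{P:tail} give $\Norm{u(\tau,x)-u(1,x)}_1\to0$ for each $\tau>0$. For part (2), let $Z(\tau)$ be $u(\tau,x)$ or its average against a probability density in $C_c$, and let $D=\{Z(\tau_0)>K\}$. Then $\PP(D)\le1/K$. The event $D$ is preserved by nonnegative shifts of the noise, so \eqref{E:CM} gives $\E[Z(\tau);D^c]\le\E[Z(\tau_0);D^c]\to0$ for $\tau\ge\tau_0$. It remains to take $K$ large and $\tau_0$ small.
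\end{example}

\section{Some preliminaries}\label{S:Pre}

From now on $\theta$ is given by \eqref{E:theta} and $\e$ is small. We use $\PP,\E$ for the noise and $\bP,\bE$ for Brownian motions, which have generator $\Delta$ and are independent of $W$. The constants $c,C$ do not depend on $\e$. We put
\[
p_t(x)=(4\pi t)^{-2}e^{-|x|^2/4t},\qquad G(x)=\int_0^\infty p_t(x)\ud t=\frac1{4\pi^2|x|^2},\qquad G_\e=G*\gamma_\e .
\]

\subsection{Skorohod solution and overlaps}

For paths $B,B'$ of durations $t,t'$, set
\[
h_B=\sqrt\theta\int_0^t\varrho_\e(\cdot-B_s)\ud s,\qquad V_B=\theta\int_0^t\gamma_\e(\cdot-B_s)\ud s,
\]
and define their {\it overlap} by
\[
\Xi(B,B'):=\langle h_B,h_{B'}\rangle=\int_0^{t'}V_B(B'_r)\ud r\ge0 .
\]
Let $\cE(h)=\exp(W(h)-\Norm h_2^2/2)$, and let $J_n$ be the projection on the $n$-th Wiener chaos. The mild solution is given by the Feynman--Kac formula (see, e.g., \cite{HHNT})
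\begin{equation}\label{E:FK}
u(t,x)=\bE_x\,\cE(h_B).
\end{equation}
Comparing coefficients in $\E\prod_i\cE(z_ih_i)=\exp\sum_{i<j}z_iz_j\langle h_i,h_j\rangle$ gives
\begin{equation}\label{E:diagram}
\E\prod_{i=1}^kJ_{n_i}\cE(h_i)=\sum\ \prod_{i<j}\frac{\langle h_i,h_j\rangle^{m_{ij}}}{m_{ij}!},
\end{equation}
where the sum runs over the loopless multigraphs $(m_{ij})$ with degrees $n_1,\dots,n_k$. By the Cameron--Martin theorem, for any event $D$,
\begin{equation}\label{E:CM}
\E[\cE(h);D]=\PP(W+h\in D).
\end{equation}
Finally, if $B'$ is independent of $B$ and has initial density $f$, then
\begin{equation}\label{E:leaf}
\bE\left[\Xi(B,B')\mid B\right]\le\theta\,t\,t'\Norm f_\infty .
\end{equation}

\subsection{Some asymptotics for Brownian functionals}

Let $V\ge0$ be bounded with compact support, and let $\psi^V_n(x)=\frac1{n!}\bE_x\left(\int_0^\infty V(B_s)\ud s\right)^n$. Kac's formula states that $\psi_0^V=1$ and $\psi^V_{n+1}=G*(V\psi^V_n)$. It implies Khasminskii's bounds
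\begin{equation}\label{E:Khas}
\psi_n^V\le\Norm{G*V}_\infty^n,\qquad \bP_x\left(\int_0^\infty V(B_s)\ud s>y\Norm{G*V}_\infty\right)\le2e^{-y/2}.
\end{equation}
The constant $\M(V)$ is the norm of the operator $V^{1/2}GV^{1/2}$ on $L^2(\R^4)$, and $V^{1/2}\psi_n^V=(V^{1/2}GV^{1/2})^nV^{1/2}$. Together with Schur's test, this gives
\begin{equation}\label{E:BS}
\M(V)\le\Norm{G*V}_\infty,\qquad\int V\psi^V_n\le\M(V)^n\Norm V_1 .
\end{equation}
If $\M(V)<1$, then $\Psi^V(x):=\bE_x\exp\int_0^\infty V(B_s)\ud s$ satisfies $V^{1/2}\Psi^V\in L^2$ and
\begin{equation}\label{E:Psi}
\Psi^V=1+G*(V\Psi^V),\qquad \int V\Psi^V\le\frac{\Norm V_1}{1-\M(V)}.
\end{equation}

The next two lemmas are proved in the appendix.

\begin{lemma}\label{L:Hardy}
Let $\mathcal R_\e=\sup_x\int_0^1(|B_s-x|^2+\e^2)^{-1}\ud s$. Then $\bE\exp(\mathcal R_\e/32)\le C\e^{-5}$.
\end{lemma}

Thus $\Norm{\mathcal R_\e}_{L^p(\bP)}\le C(\ell+p)$. Both $G_\e(x)$ and $\e^2\gamma_\e(x)$ are at most $C(|x|^2+\e^2)^{-1}$. By \eqref{E:Khas}, for independent Brownian paths of bounded durations with arbitrary starting points,
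\begin{equation}\label{E:moments}
\big\|\Norm{G*V_B}_\infty\big\|_{L^p(\bP)}\le C,\qquad\Norm{\Xi(B,B')}_{L^p(\bP)}\le Cp,\qquad 1\le p\le\ell .
\end{equation}

We measure time on the logarithmic scale $\xi(r):=\log^+(r/\e^2)/(2\ell)$.

\begin{lemma}\label{L:LLN}
Let $B,B'$ be independent Brownian motions started at $0$. Uniformly in $s,\tau\in[0,1]$, in $|y|\le2\e$, and in $\phi$ in a bounded subset of $\mathrm{Lip}[0,1]$,
\[
\bE\left|\frac1\ell\int_0^\tau G_\e(y+B'_s+B_r)\,\phi(\xi(r))\ud r-\frac1{8\pi^2}\int_{\xi(s)}^{\xi(s\vee\tau)}\phi\right|\longrightarrow0 .
\]
\end{lemma}

\begin{proposition}\label{P:overlap}
Let $B^1,\dots,B^k$ be independent Brownian motions started at $0$, with fixed durations $t_i>0$. Let $|y_i|\le2\e$ and $\Xi_{ij}=\Xi(y_i+B^i,y_j+B^j)$. Then $(\Xi_{ij})_{i<j}$ converges in law and in all moments to $(\hth\,\Gamma_{ij})_{i<j}$, where the $\Gamma_{ij}$ are independent Gamma variables of shape $1/2$ and scale one. Moreover, $(\Xi_{ij})$ is asymptotically independent of the endpoints $(B^i_{t_i})$.
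\end{proposition}

\begin{proof}
By \eqref{E:moments}, it is enough to prove convergence in law.

\medskip\noindent{\bf Step 1.} We have $\bE\gamma_\e(y+B^i_s-B^j_r)\le C(s+r+\e^2)^{-2}$. Hence the times $s\le\e^2\ell$ contribute $O(\theta\log\ell)$ to $\bE\,\Xi_{ij}$, and the times $s\ge\tau$, $r\le T$ contribute $O(\theta T/\tau)$. After time $\e^2\ell$, the laws of $y_i+B^i$ and $B^i$ are $o(1)$ apart in total variation. So we may take $y_i=0$. We may also change the durations, and let one of them be infinite. Taking all durations equal to $\ell^{-1/2}$ shows the asymptotic independence of the endpoints.

We use induction on $k$, with $t_k=\infty$ and $t_i=1$ for $i<k$. Fix $z_1,\dots,z_{k-1}\ge0$, and put $V=\sum_{i<k}z_iV_{B^i}$ and $\psi_n=\psi_n^V$. Then $n!\,\psi_n(0)$ is the $n$-th conditional moment of $\sum_{i<k}z_i\Xi_{ik}$ given $B^1,\dots,B^{k-1}$.

\medskip\noindent{\bf Step 2.} For $j<k$, define polynomials by $\phi^j_0=1$ and
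\[
\phi^j_{n+1}(\xi)=\hth\Big(z_j\,\xi\,\phi^j_n(\xi)+\frac12\sum_{i<k}z_i\int_\xi^1\phi^i_n\Big).
\]
We claim that, uniformly in $s\le2^{-n}$ and $|y|\le2\e$,
\begin{equation}\label{E:claim}
\psi_n(B^j_s+y)-\phi^j_n(\xi(s))\longrightarrow0\quad\text{in }L^3(\bP).
\end{equation}
By \eqref{E:Khas} and \eqref{E:moments}, $\Norm{\psi_n}_\infty$ is bounded in every $L^p(\bP)$, so convergence in $L^1(\bP)$ suffices. Assume \eqref{E:claim} for $n$, let $s\le2^{-n-1}$, and write
\[
\psi_{n+1}(B^j_s+y)=\theta\sum_{i<k}z_i\int_0^1\!\ud r\int\gamma_\e(y')\,G(B^j_s+y-B^i_r-y')\,\psi_n(B^i_r+y')\ud y'.
\]
Under $\bP\otimes\gamma_\e(y')\mathrm dy'$, the argument of $G$ has a density bounded by $C(|s-r|+\e^2)^{-2}$. So the factor $G$ has $L^{3/2}$ norm at most $C(|s-r|+\e^2)^{-1}$. By H\"older's inequality we may replace $\psi_n(B^i_r+y')$ by $\phi^i_n(\xi(r))$: the error is $o(\theta\ell)$ from $r\le2^{-n}$ and $O(\theta)$ from $r>2^{-n}$.

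Now apply Lemma \ref{L:LLN}, writing $\xi=\xi(s)$. A term $i\ne j$ gives $\frac\hth2z_i\int_\xi^1\phi_n^i$. In the term $i=j$, the times $r>s$ satisfy $\xi(r)=\xi\vee\xi(r-s)+O(1/\ell)$, and they give $\frac\hth2z_j\big(\xi\phi^j_n(\xi)+\int_\xi^1\phi^j_n\big)$. The times $s/2<r<s$ give $\frac\hth2z_j\xi\phi^j_n(\xi)$, and the times $r\le s/2$ give $O(\theta)$. This proves \eqref{E:claim} for $n+1$.

\medskip\noindent{\bf Step 3.} Each $\phi_n^j$ is homogeneous of degree $n$ in $z$. For small $z$, the sums $\Phi_j=\sum_n\phi^j_n$ converge and satisfy
\[
(1-\hth z_j\xi)\,\Phi_j(\xi)=\Sigma(\xi):=1+\frac\hth2\sum_{i<k}z_i\int_\xi^1\Phi_i .
\]
Hence $\Sigma'/\Sigma=-\frac12\sum_i\hth z_i/(1-\hth z_i\xi)$ and $\Sigma(1)=1$, so that $\Phi_j(0)=\prod_{i<k}(1-\hth z_i)^{-1/2}$. This is the moment generating function of $(\hth\Gamma_{ik})_{i<k}$. By \eqref{E:claim} with $s=0$ and $y=0$, all conditional moments of $(\Xi_{ik})_{i<k}$ converge in probability to the moments of this vector. Since these determine its law, the conditional law converges in probability as well. This completes the induction.
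\end{proof}

\section{Asymptotics of the variational constant}\label{S:trace}

This section is devoted to Theorem \ref{T:trace}.

\begin{proof}[Proof of Theorem \ref{T:trace}]
Since $\Norm{\mu_\e}_1=1$, we have $\M(\mu_\e)\ge\langle\mu_\e,G*\mu_\e\rangle$. Lemma \ref{L:LLN}, applied forward and backward from each time in $(0,1)$, shows that $\langle\mu_\e,G*\mu_\e\rangle/\ell\to1/(4\pi^2)$ in $L^1(\bP)$. It remains to prove \eqref{E:trace}. Set
\[
N=\lceil\log_2(\ell/\e^2)\rceil,\qquad m=\lceil20\log_2\ell\rceil,\qquad M=\lceil\ell^{1/10}\rceil,\qquad\kappa=\frac{\log2}{8\pi^2},
\]
so that $\kappa N\sim\ell/(4\pi^2)$. For $0\le k<N+M$ let
\[
r_k=2^{-k/2},\qquad K_k=\int_{2^{-k-1}}^{2^{-k}}p_\tau\ud\tau,
\]
and let $\bK_k$ be the operator on $L^2[0,1]$ with kernel $K_k(B_s-B_t)$. It is nonnegative definite. Note that $\Norm{G*K_k}_\infty=G*K_k(0)=\kappa/2$.

Let $\Omega_0$ be the event that $\mathcal R_{\e^2}\le C\ell$ and that $|B_s-B_t|\le C(\ell2^{-j})^{1/2}$ whenever $|s-t|\le2^{-j}$ and $0\le j\le2N$. For $C$ large, $\bP(\Omega_0^c)\le\e^{10}$. All bounds below are understood on $\Omega_0$. On this event,
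\begin{equation}\label{E:Schur}
\text{a kernel bounded by $Cr_k^{-2}e^{-c|B_s-B_t|^2/r_k^2}$ has row sums and norm at most $C\ell$.}
\end{equation}

\medskip\noindent{\bf Step 1.} We first reduce the problem to the operators $\bK_k$. Split $G=\int_0^{2^{-N}}p_\tau\ud\tau+K+\int_1^\infty p_\tau\ud\tau$, where $K=\sum_{k<N}K_k$. The first part contributes at most $2^{-N}\Norm{\mu_\e}_\infty\le C$ to the norm of $\mu_\e^{1/2}G\mu_\e^{1/2}$. The last part is a bounded kernel and also contributes at most $C$. Viewing $K$ as a convolution operator, we see that it contributes
\[
\sup_{\Norm g_2=1}\int\gamma_\e(y)\int_0^1(K^{1/2}g)^2(B_s+y)\ud s\ud y\le\sup_{\Norm g_2=1}\int_0^1(K^{1/2}g)^2(B_s)\ud s=\Big\|\sum_{k<N}\bK_k\Big\| .
\]
So it suffices to show that the last norm is at most $(1+3\eta)\kappa N$ outside an event of probability $\e^c$.

\medskip\noindent{\bf Step 2.} Next we study a single scale. Let $E_j$ be the projection on the functions that are constant on dyadic intervals of length $2^{-j}$, with $E_j=0$ for $j<0$. We claim that outside an event of probability $\e$, for all $k<N$,
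\begin{equation}\label{E:single}
\Norm{\bK_k(1-E_{k+m})}\le\ell^{-2},\qquad\Norm{\bK_kE_{k-2m}}\le C,\qquad\Norm{E_{k-2m}\bK_kE_{k-2m}}\le\kappa+2/\ell .
\end{equation}
By the modulus of continuity, the kernel of $\bK_k(1-E_{k+m})$ is $(\ell2^{-m})^{1/2}$ times a kernel as in \eqref{E:Schur}. This gives the first bound.

For the other two we may assume $k\ge2m$. Call the dyadic intervals of length $2^{m-k}$ {\it short} and those of length $2^{2m-k}$ {\it long}. Write $\bK_k=\bK'+\bK''$, where $\bK'$ keeps the pairs $(s,t)$ lying in the same short interval.

For a short interval $I$, the potential $U=\int_IK_k(\cdot-B_s)\ud s$ satisfies $\Norm{G*U}_\infty\le C2^{-k}\ell$ on $\Omega_0$. Condition on the increments of $B$ in $I$, and apply \eqref{E:Khas} to the path after $I$ and to the reversed path before $I$. Outside an event of probability $\e^{10}$ we get $\int_I\bK''1\le C2^{-k}\ell^2$. Take a union bound over the at most $N2^N$ pairs $(k,I)$. Then, for $g$ constant on short intervals, the Cauchy--Schwarz inequality gives
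\[
\Norm{\bK''g}_2^2\le\Norm{\bK''1}_\infty\int_0^1g^2\,\bK''1\le C\ell^32^{-m}\Norm g_2^2\le\ell^{-2}\Norm g_2^2 .
\]

For such $g$ we have $\bK'g=Rg$ with $R=\bK'1$. The averages of $R$ over the short intervals are i.i.d., and so are those of $R^2$. By \eqref{E:Khas}, applied on both sides of a given time, their means are at most $\kappa$ and $C$, respectively. On $\Omega_0$ they are at most $C\ell^2$, so we may truncate them at this level. By Hoeffding's inequality, the average of $R$ or $R^2$ over a given long interval exceeds $\kappa+1/\ell$ or $C+1/\ell$, respectively, with probability at most $\exp(-c2^m\ell^{-6})$. Another union bound proves \eqref{E:single}.

\medskip\noindent{\bf Step 3.} Now we treat the thick parts of the path. Let $\bA_j=\sum_{j\le k<j+M}\bK_k$. We claim that outside an event of probability $\e^c$,
\begin{equation}\label{E:band}
\Norm{\bA_j}\le\kappa\,(j+2\eta N)\qquad\text{for all }0\le j<N .
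\end{equation}

{\it Localization.} Tile $\R^4$ by cubes of side $\ell r_j$, and keep in $\bA_j$ only the pairs for which $B_s$ and $B_t$ lie in the same cube. Averaged over all translates of the tiling, the discarded kernel is at most $2|x|(\ell r_j)^{-1}\sum_{j\le k<j+M}K_k(x)$ at $x=B_s-B_t$. By \eqref{E:Schur}, its norm is at most $C\sum_{k\ge j}r_k/r_j\le C$. A cube first visited during $[i2^{-j},(i+1)2^{-j}]$ lies within distance $3\ell r_j$ of $B_{i2^{-j}}$. By the Markov property and scaling,
\begin{equation}\label{E:loc}
\Norm{\bA_j}\le C+\max_{0\le i<2^j}Y_i,
\end{equation}
where each $Y_i$ has the law of
\[
Y=\sup_{\Norm g\le1}\int f_g^2\ud\nu,\qquad f_g=\sum_{k<M}f_{g,k},\qquad f_{g,k}=\int_{2^{-k-1}}^{2^{-k}}p_{\tau/2}*g_\tau\ud\tau .
\]
Here $g\in L^2([2^{-M},1]\times\R^4)$, and $\nu$ is the total occupation measure of a Brownian motion started at $0$, restricted to $\{|x|\le3\ell\}$. We have used that the map $T:g\mapsto f_g$ has $TT^*$ with kernel $\sum_{k<M}K_k$.

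Let $\Norm g\le1$. The Cauchy--Schwarz inequality, applied to the Fourier transform for the first bound, gives
\begin{equation}\label{E:fg}
\Norm{f_g}_2\vee\Norm{\nabla f_g}_2\le1,\qquad r_k|f_{g,k}|+r_k^2|\nabla f_{g,k}|\le C,\qquad\sum_Qr_k^2\sup_Qf_{g,k}^2\le C,
\end{equation}
where $Q$ runs over the grid cubes of side $r_k$. For the last bound, use $f_{g,k}^2\le r_k^2\int_{2^{-k-1}}^{2^{-k}} p_{\tau/2}*g_\tau^2\ud\tau$ and $\sum_Q\sup_{x\in Q}p_{\tau/2}(x-y)\le Cr_k^{-4}$.

{\it One test function.} The sharp Sobolev inequality \cite{Tal} reads $S\Norm f_4^2\le\Norm{\nabla f}_2^2$ with $S^2=32\pi^2/3$. Using it twice, we see that $U=8\pi^2f_g^21_{\{|x|\le3\ell\}}$ satisfies
\[
\M(U)\le8\pi^2/S^2=3/4 .
\]
Also $\Norm U_\infty\le C2^M$ and $\Norm U_1\le C$. The Markov property at time $2^{-M}$ and \eqref{E:Psi} give $\Psi^U(0)\le C(1+4\Norm{G*p_{2^{-M}}}_\infty\Norm U_1)\le C2^M$. Therefore
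\begin{equation}\label{E:one}
\bP\left(\int f_g^2\ud\nu>\kappa y\right)\le C2^{M-y},\qquad y>0.
\end{equation}

{\it A small net.} Let $\delta=M^{-3}$. Consider the functionals $g\mapsto r_kf_{g,k}(x)=\langle g,e\rangle$ for $k<M$, $x\in\delta r_k\mathbb Z^4$ and $|x|\le4\ell$. There are at most $e^{CM}$ of them, and $\Norm e\le C_0$. We use the standard greedy covering argument. As long as $|\langle g,e\rangle|>\delta/2$ for some $e$, subtract $\pm\delta e/(2C_0^2)$ from $g$. This lowers $\Norm g^2$ by at least $\delta^2/(4C_0^2)$, so the procedure stops after at most $C\delta^{-2}$ steps. Choosing one starting vector for each possible list of steps gives a subset $\mathcal N$ of the unit ball with $|\mathcal N|\le e^{CM^7}$. Every $g$ in the unit ball can be written as $g_0+h$ with $g_0\in\mathcal N$, $\Norm h\le2$ and $|\langle h,e\rangle|\le\delta$ for all $e$. By \eqref{E:fg}, $r_k|f_{h,k}|\le C\delta$ on $\{|x|\le3\ell+2\}$.

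{\it The remainder.} If $F$ is a union of at most $\delta^{-2}$ grid cubes of side $r_k$, then $\Norm{G*1_F}_\infty\le C|F|^{1/2}\le Cr_k^2/\delta$. At most $e^{CM^7}$ such unions can be formed from the cubes that meet $\{|x|\le3\ell\}$, and $M^7=o(\ell)$. By \eqref{E:Khas}, outside an event of probability $\e^{10}$, all of them satisfy $\nu(F)\le C\ell r_k^2/\delta$, for all $k<M$. Then the $\delta^{-2}$ largest of the numbers $\nu(Q)/r_k^2$ have sum at most $C\ell/\delta$, and each of the others is at most $C\ell\delta$. We use $r_k^2f_{h,k}^2\le C\delta^2$ on the first group and the last bound of \eqref{E:fg} on the second. This gives $\int f_{h,k}^2\ud\nu\le C\delta\ell$, whence
\[
\int f_h^2\ud\nu\le CM^2\delta\ell=o(N).
\]

Combining this with \eqref{E:one} for $g_0\in\mathcal N$ and $y=j+\eta N$, we obtain
\[
\bP\left(Y>\kappa\left(j+\tfrac32\eta N\right)\right)\le\e^{10}+e^{CM^7}2^{-j-\eta N}.
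\]
A union bound over $i$ and $j$ in \eqref{E:loc} proves \eqref{E:band}.

\medskip\noindent{\bf Step 4.} Finally we add up the scales. Let $M'=M+3m$ and fix an integer $a\in[-M',0)$. For those $i\ge0$ with $k_i:=a+iM'<N$, put
\[
I_i=[k_i,k_i+M)\cap[0,N)\cap\mathbb Z,\qquad\mathbf T_i=\sum_{k\in I_i}\bK_k .
\]
Let $F_i=E_{k_i-2m}$ for all $i\ge0$. Then $F_0=0$ and $F_{i+1}=E_{k_i+M+m}$, and the projections $P_i=F_{i+1}-F_i$ are mutually orthogonal. Let $\Norm h_2=1$ and write $h=F_ih+P_ih+(1-F_{i+1})h$. By \eqref{E:single} and \eqref{E:band},
\[
\langle h,\mathbf T_ih\rangle\le\kappa(k_i^++2\eta N)\Norm{P_ih}^2+\left(\kappa+\frac2\ell\right)|I_i|\sum_{i'<i}\Norm{P_{i'}h}^2+CM\Norm{P_ih}+\frac{2M}{\ell^2}.
\]
Sum over $i$. Since $\sum_{i'>i}|I_{i'}|\le N-k_i^+$, the total coefficient of each $\Norm{P_ih}^2$ is at most $(1+2\eta)\kappa N+C$. The last two terms sum to $O(\sqrt{MN})=o(N)$. Thus
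\[
\Big\|\sum_i\mathbf T_i\Big\|\le(1+2\eta+o(1))\kappa N .
\]
Each $k<N$ belongs to $\bigcup_iI_i$ for exactly $M$ of the $M'$ values of $a$, and $M'/M\to1$. Averaging over $a$ gives the bound required in Step 1.
\end{proof}

By scaling, if $B$ has duration $T$ and $\e/\sqrt T$ is small, then
\begin{equation}\label{E:traceT}
\bP\left(\M(V_B)>(1+\eta)\,\hth\,\frac{\log(\sqrt T/\e)}{\ell}\right)\le(\e/\sqrt T)^c .
\end{equation}

\section{Existence of the limit and the phase transition}\label{S:main}

We now prove Theorem \ref{T:main}. The key point for part (1) is that the chaos expansion converges in $L^1(\Omega)$ uniformly as $\e\to0$, even though its $L^2(\Omega)$ norm blows up.

\begin{proposition}\label{P:tail}
Let $\hth<1$ and $1<z<1/\hth$, and let $f\in C_c(\R^4)$ be a probability density. For both $Z=u(t,x)$ and $Z=\theta^{-1/2}\langle u(t,\cdot),f\rangle$,
\[
\limsup_{\e\to0}\Big\|Z-\sum_{n\le m}J_nZ\Big\|_{L^1(\Omega)}\le Cz^{-m/2},\qquad m\ge1 .
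\]
\end{proposition}

\begin{proof}
Fix $q\in(z\hth,1)$. Let $\tilde B$ be a Brownian motion of duration $t+1$, let $V=zV_{\tilde B}$, and set
\[
A=\left\{\M(V)\le q,\ \Norm V_\infty\le C\e^{-2}\right\}.
\]
By \eqref{E:traceT} and Lemma \ref{L:Hardy}, $\bP(A^c)\le\e^c$. On $A$, \eqref{E:Psi} shows that $\Psi=\Psi^V$ is a positive solution of $-\Delta\Psi=V\Psi$ with $\int V\Psi\le C\theta$. Harnack's inequality on balls of radius $2\e$ gives $\Psi\le C\gamma_\e*\Psi$. Hence, on $A$,
\begin{equation}\label{E:quenched}
\int_0^1\Psi(\tilde B_s)\ud s\le\frac C\theta\int V\Psi\le C,\qquad\sup_y\int f(\cdot+y)(\Psi-1)\le\Norm{G*f}_\infty\int V\Psi\le C\theta .
\end{equation}

Realize the path in \eqref{E:FK} as $B_s=x+\tilde B_{\tau+s}-\tilde B_\tau$, $s\le t$, where $\tau$ is independent and uniform on $[0,1]$. Let $B'$ be an independent copy, with corresponding event $A'$. Integrating first over $B'$ and using \eqref{E:quenched}, we get
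\[
\bE\left[1_Ae^{z\Xi(B,B')}\right]\le\bE\left[1_A\Psi(\tilde B_\tau)\right]\le C .
\]
Let $Z=u(t,x)$ and $Z_A=\bE[1_A\cE(h_B)]$. By \eqref{E:diagram} and $\Xi\ge0$,
\[
\Norm{J_nZ_A}_2^2=\frac1{n!}\bE\left[1_A1_{A'}\Xi^n\right]\le Cz^{-n}.
\]
Moreover $\Norm{Z-Z_A}_1=\bP(A^c)\le\e^c$. By \eqref{E:moments},
\[
\Norm{J_n(Z-Z_A)}_2^2=\frac1{n!}\bE\left[1_{A^c}1_{A'^c}\Xi^n\right]\le C_n\e^c .
\]
This proves the first case. In the second case the starting points have density $f$, and \eqref{E:quenched} gives $\bE[1_A(e^{z\Xi}-1)]\le C\theta$. The same argument applies, because $\e^c=o(\theta)$.
\end{proof}

\begin{proof}[Proof of part (1-i) of Theorem \ref{T:main}]
Let $N_1,N_2,\dots$ be independent standard normal variables, and define $X_n$ by
\[
X(w)=\sum_{n\ge0}X_nw^n:=\exp\sum_{n\ge1}\left(\Big(\frac{\hth^n}{2n}\Big)^{1/2}N_nw^n-\frac{\hth^n}{4n}w^{2n}\right).
\]
The series converges almost surely for $|w|<\hth^{-1/2}$, and $X(1)$ has the log-normal law in (1-i). Moreover,
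\[
\E\prod_iX(w_i)=\prod_{i<j}(1-\hth w_iw_j)^{-1/2}=\bE\exp\sum_{i<j}w_iw_j\,\hth\,\Gamma_{ij}.
\]
By \eqref{E:diagram} and Proposition \ref{P:overlap}, all mixed moments of $(J_nu(t,x))_{1\le n\le m}$ converge to those of $(X_n)_{1\le n\le m}$. The map $(N_n)_{n\le m}\mapsto(X_n)_{1\le n\le m}$ is a triangular polynomial map with a polynomial inverse. Applying this inverse to $(J_nu(t,x))_{1\le n\le m}$ gives a vector whose moments converge to Gaussian moments, and which therefore converges in law. Hence $\sum_{n\le m}J_nu(t,x)\Rightarrow\sum_{n\le m}X_n$. Proposition \ref{P:tail} allows us to let $m\to\infty$.
\end{proof}

The next two proofs use H\"older's inequality in the form
\begin{equation}\label{E:Holder}
\bE[TR]\le(\bE T)^{5/6}\left(\bE[TR^6]\right)^{1/6},\qquad T,R\ge0 .
\end{equation}

\begin{proof}[Proof of part (1-ii) of Theorem \ref{T:main}]
By linearity we may take the test functions to be probability densities. Put $Z_n(t,f)=\theta^{-1/2}J_n\langle u(t,\cdot),f\rangle$ for $n\ge1$. The covariance of $\langle v(t,\cdot),f\rangle$ and $\langle v(t',\cdot),f'\rangle$ is
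\[
\mathcal C=\int_0^t\!\int_0^{t'}\langle f,p_{s+r}*f'\rangle\ud r\ud s .
\]

\noindent{\bf Step 1.} We have $\E[Z_n(t,f)Z_n(t',f')]=\bE\,\Xi(B,B')^n/(\theta\, n!)$, where $B,B'$ have initial densities $f,f'$. Write one factor $\Xi$ as $\theta\iint\gamma_\e(B_s-B'_r)\ud r\ud s$. Cut $B$ at time $s$ and $B'$ at time $r$, and reverse the two initial pieces. The covariance becomes
\[
\frac1{n!}\int_0^t\!\int_0^{t'}\!\int\gamma_\e(y)\,\bE\left[F(y+B^1_s-B^3_r)\,(\Xi_{13}+\Xi_{14}+\Xi_{23}+\Xi_{24})^{n-1}\right]\ud y\ud r\ud s .
\]
Here $F(w)=\int f(x+w)f'(x)\ud x$, and the four independent paths $y+B^1$, $y+B^2$, $B^3$, $B^4$ have durations $s$, $t-s$, $r$, $t'-r$. By Proposition \ref{P:overlap}, the sum of the four overlaps converges to $\hth$ times a Gamma variable of shape $2$, independent of the endpoints. The moment of order $n-1$ of that variable is $n!$. So the covariance tends to $\hth^{n-1}\mathcal C$.

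\medskip\noindent{\bf Step 2.} Expand a mixed moment of the $Z_n$ by \eqref{E:diagram}. Each term factorizes over the connected components of the multigraph. Consider a component with $k\ge3$ vertices, and let $T$ be the product of the overlaps along a spanning tree. Removing leaves one at a time with \eqref{E:leaf} gives $\bE T\le C\theta^{k-1}$. By \eqref{E:Holder} and \eqref{E:moments}, the component contributes $O(\theta^{5(k-1)/6-k/2})=o(1)$.

Thus only pairings survive, and the $Z_n$ converge jointly to a Gaussian family. Its members with different $n$ are independent. Since $\sum_{n\ge1}\hth^{n-1}=(1-\hth)^{-1}$, Proposition \ref{P:tail} completes the proof.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem \ref{T:main}]
Let $\theta'<\theta$, and write $W=\sqrt{\theta'/\theta}\,W'+\sqrt{1-\theta'/\theta}\,W''$ with independent white noises. By \eqref{E:FK}, $\E[u_{\e,\theta}\mid W']$ has the law of $u_{\e,\theta'}$. If $\hth\ge1$, Jensen's inequality and part (1-i) give, for every $\hth'<1$,
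\[
\limsup_{\e\to0}\E\sqrt{u(t,x)}\le(1-\hth')^{1/16}.
\]
Letting $\hth'\uparrow1$ proves the first assertion.

Now let $\hth>1$. We may assume that $f$ is a probability density. Then $Z=\langle u(t,\cdot),f\rangle=\bE\,\cE(h_{B^0})$, where $B^0$ has duration $t$ and initial density $f$. We construct a statistic that distinguishes $W$ from $W+h_{B^0}$. Choose $\delta>0$ and $\eta\in(0,1)$ with
\[
\lambda:=(1-\delta)\hth>1,\qquad(\lambda-\eta)^2>\lambda+\eta,
\]
and set $L=\e^\delta$ and $n=\lceil\sqrt\ell\rceil$. Let $Q$ be a large ball. Let $B^1,B^2$ be independent Brownian motions of duration $L^2$, started uniformly in $Q$. Write $V_i=V_{B^i}$ and $\Xi_{ij}=\Xi(B^i,B^j)$, and define
\[
Y=L^{-2}|Q|\;\bE\,J_n\cE(h_{B^1}).
\]

\noindent{\bf Step 1.} We bound the variance of $Y$. Integrating the starting point of $B^2$ over all of $\R^4$ and using \eqref{E:BS}, we get
\[
\E Y^2=\frac{|Q|^2}{L^4\,n!}\bE\,\Xi_{12}^n\le\frac{|Q|}{L^2}\,\bE\int V_1\psi_{n-1}^{V_1}\le|Q|\,\theta\,\bE\,\M(V_1)^{n-1}.
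\]
By \eqref{E:traceT}, $\M(V_1)\le\lambda+\eta$ outside an event of probability $\e^c$. By \eqref{E:BS} and \eqref{E:moments}, that event contributes at most $C^n\e^{c/2}=o(1)$. Hence $\E Y^2\le(\lambda+\eta)^n$ for small $\e$.

\medskip\noindent{\bf Step 2.} We bound the mean after the shift. Given $B^0$,
\begin{equation}\label{E:shift}
Y(W+h_{B^0})=\frac{|Q|}{L^2}\sum_{k=0}^n\bE\left[\frac{\Xi_{01}^k}{k!}\,J_{n-k}\cE(h_{B^1})\,\Big|\,B^0\right].
\end{equation}
The term $k=n$ does not depend on $W$; call it $m(B^0)$. Let $g=\int_0^{L^2/n}p_\tau\ud\tau$. Write $\Xi_{01}^n/n!$ as an integral over ordered times, and keep only time increments below $L^2/n$. If $B^0$ stays at distance at least $1$ from $Q^c$, then $g*1_Q\ge L^2/(2n)$ on the support of $V_0$, and so
\[
m(B^0)\ge\frac1{2n}\left\langle V_0^{1/2},\big(V_0^{1/2}gV_0^{1/2}\big)^{n-1}V_0^{1/2}\right\rangle\ge\frac{\theta t}{2n}\left(\frac{\langle V_0,g*V_0\rangle}{\theta t}\right)^{n-1}.
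\]
The second step is Jensen's inequality for the spectral measure of a nonnegative definite operator.

In $\langle V_0,g*V_0\rangle$, keep only the pairs of times at distance at most $L^2/n$, and use $g\ge G-Cn/L^2$. Since $\xi(L^2/n)\to1-\delta$, Lemma \ref{L:LLN} shows that $\langle V_0,g*V_0\rangle/(\theta t)\ge\lambda-\eta$ with probability tending to one. On these two events,
\[
m(B^0)\ge m_*:=\frac{\theta t}{2n}(\lambda-\eta)^{n-1},\qquad\text{and}\qquad\frac{m_*^2}{(\lambda+\eta)^n}\to\infty .
\]

\noindent{\bf Step 3.} We bound the other terms of \eqref{E:shift}, which are orthogonal. The term $k=0$ is $Y$. For $1\le k<n$, the second moment under $\bP\otimes\PP$ is at most $CL^{-4}\bE[\Xi_{01}^k\Xi_{02}^k\Xi_{12}^{n-k}]$. Apply \eqref{E:Holder} with $T=\Xi_{01}\Xi_{12}$, for which $\bE T\le CL^6$ by \eqref{E:leaf}. Using \eqref{E:moments} with $p=12n$, we get the bound $CL(Cn)^{2n}$. Its sum over $k$ tends to zero, since $n\log n=o(\ell)$.

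Let $D=\{Y>m_*/2\}$. Chebyshev's inequality and \eqref{E:CM} now give
\[
\PP(D)\to0,\qquad\limsup_{\e\to0}\E[Z;D^c]\le\bP\left(B^0\text{ comes within distance $1$ of }Q^c\right).
\]
The last probability is arbitrarily small for large $Q$. Hence $Z\to0$ in probability.
\end{proof}

\section{Upper bound of the asymptotics}\label{S:upper}

The upper bound in \eqref{E:asym} follows from the next proposition and \eqref{E:scale}. One takes $\hth=1+\delta/(16\pi^2)$ and defines $\e$ by \eqref{E:theta}, so that $\e^2=\exp(-(8\pi^2+\delta/2)/\theta)$.

\begin{proposition}
Let $\hth>1$. There is $c_1>0$ such that, for small $\e$ and with $m=\lfloor c_1\sqrt\theta\,t\rfloor\ge1$,
\[
\PP\left(u(t,0)>e^{-m/2}\right)\le4e^{-m/2}.
\]
\end{proposition}

\begin{proof}
It suffices to find an event $D$ with $\PP(D)\le2e^{-m}$ and $\E[u(t,0);D^c]\le2e^{-m}$.

\medskip\noindent{\bf Step 1.} We construct $D$. Let $\mathcal S$ be the family of $m$-point subsets of $\mathbb Z^4$ that contain $0$, are $18$-separated, and are connected by steps of length at most $22$. The usual count of lattice animals gives $|\mathcal S|\le C^m$. For $\Lambda\in\mathcal S$, let $\Lambda^+\subset\R^4$ be its $22$-neighborhood, whose volume is at most $Cm$. For $z\in\mathbb Z^4$ let $O_z$ be the ball of radius $2$ centered at $z$, and put
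\[
Z_z=\int_{O_z}\bE_y\left[\cE(h_{B[0,t_0]});\ B[0,t_0]\subset O_z\right]\ud y .
\]
This variable depends only on the noise within distance $3$ of $z$. It has mean at most $|O_0|$, and it does not decrease under nonnegative shifts of the noise. By part (2) of Theorem \ref{T:main}, it tends to zero in probability for each fixed $t_0>0$.

Call $z$ {\it marked} if $Z_z>K$. Let $D$ be the event that, for some $\Lambda\in\mathcal S$, either at least half of the sites of $\Lambda$ are marked, or $W(1_{\Lambda^+})>\sqrt\theta\,t/2$. For $K$ large and $c_1$ small, independently of $t_0$,
\[
\PP(D)\le C^m\left(2^m(|O_0|/K)^{m/2}+e^{-c\theta t^2/m}\right)\le2e^{-m}.
\]

\noindent{\bf Step 2.} By \eqref{E:CM}, it remains to bound the probability that $W+h_{B[0,t]}\notin D$. Let $\tau_1=0$, and let $\tau_{j+1}$ be the first time after $\tau_j$ at which $B$ is at distance at least $20$ from all of $B_{\tau_1},\dots,B_{\tau_j}$. Let $z_j$ be a lattice point nearest to $B_{\tau_j}$. Then $\Lambda=\{z_1,\dots,z_m\}\in\mathcal S$.

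If $\tau_{m+1}>t$, then $\langle h_{B[0,t]},1_{\Lambda^+}\rangle=\sqrt\theta\,t$. In this case the shifted noise avoids $D$ with conditional probability at most $e^{-c\theta t^2/m}\le e^{-m}$.

For the other case, let $h_j=h_{B[\tau_j+t_0,\tau_j+2t_0]}$. Say that $j$ {\it fails} if $B$ leaves the unit ball around $B_{\tau_j}$ during $[\tau_j,\tau_j+2t_0]$, or if $Z_{z_j}(W+h_j)\le K$. Given $B$, these events are independent. Their conditional probabilities $\pi_j$ are determined by the path up to time $\tau_{j+1}$. By the strong Markov property and \eqref{E:CM},
\[
\bE\left[\pi_j\mid B[0,\tau_j]\right]\le\bP_0\Big(\max_{s\le2t_0}|B_s|\ge1\Big)+\Norm{p_{t_0}}_\infty\E[Z_0;Z_0\le K]\le\frac1{100},
\]
if we choose first $t_0$ and then $\e$ small. So at least half of the indices $j\le m$ fail with probability at most $2^m100^{-m/2}\le e^{-m}$.

If $\tau_{m+1}\le t$ and $j\le m$ does not fail, then $h_{B[0,t]}\ge h_j$, so $z_j$ is marked for the shifted noise. The two cases together give $\E[u(t,0);D^c]\le2e^{-m}$.
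\end{proof}

\section{Lower bound of the asymptotics}\label{S:lower}

The lower bound in \eqref{E:asym} follows in the same way from the next proposition, with $\hth=1-\delta/(16\pi^2)$.

\begin{proposition}
Let $\hth<1$. There is $C<\infty$ such that, for each small $\e$ and all sufficiently large $t$,
\[
\PP\left(u(t,0)<e^{-Ct}\right)\le e^{-t}.
\]
\end{proposition}

\begin{proof}
Fix $z\in(1,1/\hth)$ and let $n=\lceil t\rceil$. With $e_1$ the first unit vector, define the path event
\[
A=\left\{|B_s-10se_1|\le1\text{ for }s\le n,\quad z\M(V_{B[i-1,i+1]})\le1\text{ for }1\le i<n\right\}.
\]

\noindent{\bf Step 1.} We show that $p:=\bP_0(A)\ge e^{-Ct}$. Let $\omega_i$ be the increment path of $B$ on $[i-1,i]$. By \eqref{E:traceT}, the pair $(\omega_i,\omega_{i+1})$ violates the second condition with probability $\pi\to0$. Call $\omega_i$ {\it good} if the conditional probability of this violation given $\omega_i$ is at most $\sqrt\pi$. By Markov's inequality, $\omega_i$ is good with probability at least $1-\sqrt\pi$.

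Suppose that $|B_i-10ie_1|\le1/2$ and that $\omega_i$ is good. With conditional probability at least $c_0>0$, the next piece obeys the first condition and ends within $1/2$ of $10(i+1)e_1$. With conditional probability at least $c_0-2\sqrt\pi$, it is in addition good and obeys the second condition. Hence $p\ge(c_0/2)^n$.

\medskip\noindent{\bf Step 2.} We bound the second moment on $A$. Let $V=V_{B[0,t]}$. Choose Lipschitz functions $\chi_i(x_1)$, $i\in\mathbb Z$, supported in $\{|x_1-10i|\le7\}$, with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le1$. On $A$, only times in $[i-1,i+1]$ contribute to $V$ on the support of $\chi_i$. Therefore
\[
z\int Vf^2\le\sum_i\Norm{\nabla(\chi_if)}_2^2\le\Norm{\nabla f}_2^2+\Norm f_2^2 .
\]
So $H=\Delta+zV$ satisfies $\Norm{e^{sH}}_{2\to2}\le e^s$. On $A$ we also have $\Norm V_\infty\le C_\e$ and $\Norm V_2\le C_\e\sqrt t$, and hence $\Norm{e^H}_{2\to\infty}\le C_\e$. From $e^{tH}1=1+z\int_0^te^{sH}V\ud s$ we get $(e^{tH}1)(0)\le e^{2t}$ for large $t$. Thus, for independent paths of duration $t$,
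\begin{equation}\label{E:second}
\bE_0\left[1_Ae^{z\Xi(B,B')}\right]\le e^{2t}.
\end{equation}

\noindent{\bf Step 3.} Let $Z=\bE_0[1_A\cE(h_B)]\le u(t,0)$, and let $\bar h=Z^{-1}\bE_0[1_A\cE(h_B)h_B]$. Then $\Norm{\bar h}_2^2$ is the mean overlap of two independent paths drawn from the tilted law $Z^{-1}1_A\cE(h_B)\ud\bP_0$. Jensen's inequality and \eqref{E:second} give
\[
\E\left[Z^2e^{(z-1)\Norm{\bar h}_2^2}\right]\le e^{2t}.
\]
By the Paley--Zygmund and Markov inequalities,
\[
\PP(Z\ge p/2)\ge\frac{p^2e^{-2t}}4,\qquad\PP\left(Z\ge p/2,\ \Norm{\bar h}_2^2>Kt\right)\le\frac4{p^2}e^{(2-(z-1)K)t}.
\]
So, for a large $K$ independent of $\e$, the event $\mathcal A=\{Z\ge p/2,\ \Norm{\bar h}_2^2\le Kt\}$ has probability at least $e^{-Ct}$.

The Gaussian isoperimetric inequality \cite{Bor} states that the enlargement of $\mathcal A$ by shifts of $L^2$ norm at most $r$ has probability at least $\Phi(\Phi^{-1}(\PP(\mathcal A))+r)$, where $\Phi$ is the normal distribution function. Hence, with probability at least $1-e^{-t}$, we can write $W=W'+h$ with $W'\in\mathcal A$ and $\Norm h_2\le C\sqrt t$. For such $W$, Jensen's inequality gives
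\[
Z(W)\ge Z(W')\exp\langle\bar h(W'),h\rangle\ge\frac p2\,e^{-C\sqrt K\,t}.
\]
This proves the proposition, and with it Theorem \ref{T:asym}.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{L:Hardy}]
We may take $B_0=0$. Fix $x$ and let $\varphi(y)=(|y-x|^2+\e^2)^{-1/2}$. In dimension four,
\[
\Delta\varphi=-4\varphi^3+3|y-x|^2\varphi^5\le-\varphi^3 .
\]
So $\varphi(B_t)\exp\int_0^t\varphi^2(B_s)\ud s$ is a supermartingale. Put $R(x)=\int_0^1\varphi^2(B_s)\ud s$. Since $1/\varphi$ is $1$-Lipschitz, the Cauchy--Schwarz inequality gives
\[
\bE e^{R(x)/2}\le\left(\varphi(0)\,\bE\,\varphi(B_1)^{-1}\right)^{1/2}\le C\e^{-1/2}.
\]
Given $x$, let $x'\in\e\mathbb Z^4$ lie within $\e$ of a point of $B[0,1]$ nearest to $x$. Then $|B_s-x'|\le2|B_s-x|+\e$ for all $s\le1$, so $R(x)\le8R(x')$. Hence
\[
\bE e^{\mathcal R_\e/32}\le\sum_{x'\in\e\mathbb Z^4}\bP\Big(\max_{s\le1}|B_s|\ge|x'|-1\Big)^{1/2}\left(\bE e^{R(x')/2}\right)^{1/2}\le C\e^{-5}.\qedhere
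\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:LLN}]
Let $a=s\vee\e^2$. Since $\bE G_\e(y+B'_s+B_r)\le C/a$, the times $r\le a$ contribute $O(1/\ell)$. Next, $\sup_x\bE|\nabla G(x+B_r)|\le Cr^{-3/2}$, so that
\[
\bE\left|G_\e(y+B'_s+B_r)-G(B_r)\right|\le Ca^{1/2}r^{-3/2}.
\]
Thus for $r\ge a$ we may replace the kernel by $G(B_r)$, with a total error $O(1/\ell)$.

The process $X_w=e^{-w/2}B_{e^w}$ is stationary and ergodic, and $\bE G(X_0)=1/(16\pi^2)$. For $\tau\ge a$, the remaining integral is
\[
\frac1\ell\int_{\log a}^{\log\tau}G(X_w)\,\phi\left(1+\frac w{2\ell}\right)\ud w .
\]
Its range has length at most $2\ell$. Cut it into intervals of length $\sqrt\ell$ and one shorter interval, which is negligible. On each interval the factor $\phi$ varies by $O(\ell^{-1/2})$. The ergodic theorem in $L^1$, applied on each interval, gives the stated limit uniformly.
\end{proof}

\end{document}
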